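\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsthm,amssymb,amsmath,bm}

\theoremstyle{definition}
\newtheorem{theorem}{\indent Theorem}
\newtheorem{lemma}[theorem]{\indent Lemma}
\newtheorem{corollary}[theorem]{\indent Corollary}
\newtheorem{example}{\indent Example}

\newcommand{\F}{{\mathbb{F}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\cC}{{\mathcal{C}}}
\newcommand{\cD}{{\mathcal{D}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cH}{{\mathcal{H}}}
\newcommand{\cJ}{{\mathcal{J}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cP}{{\mathcal{P}}}
\newcommand{\cZ}{{\mathcal{Z}}}
\newcommand{\ba}{{\bm{a}}}
\newcommand{\bb}{{\bm{b}}}
\newcommand{\bc}{{\bm{c}}}
\newcommand{\bh}{{\bm{h}}}
\newcommand{\bu}{{\bm{u}}}
\newcommand{\bv}{{\bm{v}}}
\newcommand{\bx}{{\bm{x}}}
\newcommand{\by}{{\bm{y}}}
\newcommand{\bz}{{\bm{z}}}
\newcommand{\one}{{\bm{1}}}
\newcommand{\abs}[1]{\left|#1\right|}
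\newcommand{\Emph}[1]{{\textbf{\emph{#1}}}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{On Asymptotically Perfect Tur\'an Systems, Covering Designs, and Asymmetric Covering Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Tur\'an system of radius $R$ is a family of $r$-subsets of an $n$-set such that every $(r+R)$-subset contains one of them. It will be proved that, for every fixed $R$, the sphere-covering bound for these systems is attained up to a factor $1+o(1)$ as $r\to\infty$, uniformly in $n$. In particular, the Tur\'an density $t(r+1,r)$ is $(1+o(1))/r$. Earlier constructions were tight only up to a constant factor. As a consequence, covering designs whose block size exceeds their strength by a fixed amount can be asymptotically perfect for every strength, provided that the number of points outside a block tends to infinity. The asymptotic size of optimal asymmetric binary covering codes of every fixed radius is determined as well.
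\end{abstract}

\section{Introduction}
\label{sec:intro}

A covering is perfect if nothing is covered twice, and this happens for very few parameters. Allowing a slight excess does not add many more. The nearly perfect covering codes of radius one, which meet the van Wee bound~\cite{vW88} and were studied by Boruchovsky, Etzion, and Roth~\cite{BER25}, exist only when the length is a power of two. For larger radii, only perfect codes meet that bound~\cite{SS26}. The underlying question is how close to perfect a covering can be when the parameters are arbitrary. For binary codes of radius one, Kabatyanskii and Panchenko~\cite{KP88} showed that the optimal density tends to one. This paper answers the question, for every fixed radius, for coverings of one sphere of the Hamming space by words from another sphere.

We write $[m]$ for $\{1,2,\ldots,m\}$ and $\one_J$ for the binary word with support $J$. An \Emph{$(n,s,r)$ Tur\'an system} is a family of $r$-subsets of $[n]$ such that every $s$-subset of $[n]$ contains a member of the family. Its \Emph{radius} is $R=s-r$. The smallest size of such a system is denoted by $T(n,s,r)$, and the \Emph{Tur\'an density} is
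\[
t(s,r)\triangleq\sup_{n\ge s}\,T(n,s,r)\Big/\binom{n}{r}~.
\]
(The ratio is nondecreasing in $n$, so the supremum is also the limit.) Since an $r$-subset lies in $\binom{n-r}{R}$ subsets of size $s$, we have the \Emph{sphere-covering bound}
\begin{equation}
\label{eq:sphere}
T(n,s,r)\ \ge\ \binom{n}{s}\Big/\binom{n-r}{R}\ =\ \binom{n}{r}\Big/\binom{s}{R}~.
\end{equation}

Taking complements turns a Tur\'an system into a \Emph{covering design}, namely, a family of $k$-subsets of $[n]$ such that every $(k-R)$-subset lies in one of them. Its smallest size is
\begin{equation}
\label{eq:complement}
C(n,k,k-R)=T(n,n-k+R,n-k)~.
\end{equation}
Equality holds in~(\ref{eq:sphere}) precisely when this design can be chosen to be a Steiner system. Covering designs describe a covering code in the neighborhood of a word. For instance, the structure theory in~\cite{BER25} relies on the value of $C(n,3,2)$, due to Fort and Hedlund~\cite{FH58}. R\"odl~\cite{Ro85} proved that~(\ref{eq:sphere}) is asymptotically tight when $k$ is fixed and $n\to\infty$.

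The opposite range, where $r$ is much smaller than $n$, is Tur\'an's problem~\cite{Tu41}. No value $t(s,r)$ with $s>r\ge3$ is known, and much of the work has concerned the behavior for fixed $R$ and large $r$. De Caen~\cite{dC83} proved that $t(r+1,r)\ge1/r$, and he conjectured~\cite{dC94} that $r\cdot t(r+1,r)\to\infty$. The constructions of Frankl and R\"odl~\cite{FR85a} and of Sidorenko~\cite{Si97} exceed~(\ref{eq:sphere}) by a factor of order $\log r$. Pikhurko~\cite{Pi25} disproved the conjecture by showing that $\binom{r+R}{R}t(r+R,r)$ is bounded for every fixed $R$. For large $r$, his bound is $4.911$ when $R=1$, and it grows like $R\ln R$ with the radius. The bound for $R=1$ was recently improved by Gao, Kuang, Pikhurko, and Wang~\cite{GKPW26}. As far as we know, the asymptotic value had not been determined for any $R$.

In this work, we prove that for every fixed $R\ge1$,
\begin{equation}
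\label{eq:main}
\lim_{r\to\infty}\binom{r+R}{R}\,t(r+R,r)=1~.
\end{equation}
Thus, the bound~(\ref{eq:sphere}) is asymptotically tight for all $n$ simultaneously. The difficulty to be overcome is seen in the following example.

\begin{example}
\label{ex:checksum}
Let $R=1$ and $Q=\lceil s/\lambda\rceil$, where $\lambda>0$ is fixed. Label the points of $[n]$ at random by elements of $\Z_Q$, and take all the $r$-subsets whose labels sum to a randomly chosen value. This family has expected density $(1+o(1))\lambda/s$, and it covers a given $s$-subset with probability $1-e^{-\lambda}+o(1)$. For small $\lambda$, almost nothing is wasted, but little is covered. Further independent copies cover more, yet a growing part of what they cover has been covered already.\qed
\end{example}

Our construction repeats such a checksum many times without this waste. The points are split into blocks, and each step tries to delete one point from each of $R$ blocks. A step ignores the few blocks on which the later steps will act. Its failures therefore come in whole cylinders, and the codewords of the next step can be concentrated on those cylinders.

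In Section~\ref{sec:select}, we construct the sets that select the blocks on which the steps act. In Section~\ref{sec:steps}, we construct the codes used in the steps. In Section~\ref{sec:turan}, we combine these codes into Tur\'an systems and prove~(\ref{eq:main}). The consequences for covering designs and asymmetric covering codes are derived in Section~\ref{sec:codes}, and open problems are listed in Section~\ref{sec:conclude}.

Several ingredients have earlier sources. Checksums and partitions into blocks were used in~\cite{FR85a}, \cite{GS80}, \cite{KP88}. The linear forms in Section~\ref{sec:select} come from the $p$-ary Hamming code of redundancy two, a standard tool for coverings over large alphabets (e.g., see~\cite{BL84}). The recursion that completes a partial covering in Section~\ref{sec:turan} follows~\cite{CEK02}, \cite{KSV03}, \cite{Pi25}. Apart from elementary probability, the only result used without proof is the hypergraph matching theorem quoted as Theorem~\ref{thm:nibble}.

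\section{Construction of Selectors}
\label{sec:select}

In this section, we cover almost all of a product space by cylinders that have small total measure and are balanced in every direction on which they depend.

Let $R$, $\mu$, and $B>\mu R$ be positive integers. The elements of $[B]$ are called \Emph{blocks}. A \Emph{chain} is a sequence $\sigma=(I_1,I_2,\ldots,I_\mu)$ of pairwise disjoint $R$-subsets of $[B]$, and its \Emph{support} is $J(\sigma)=I_1\cup\cdots\cup I_\mu$. The number of chains is denoted by $\Lambda$. Given a set $\cZ\subseteq\F_2^B$, a \Emph{plan} is a pair $(\bz,\sigma)$, where $\bz\in\cZ$ and $\sigma$ is a chain. The \Emph{pattern} of this plan is the word $\bz+\one_{J(\sigma)}\in\F_2^B$.

\begin{lemma}
\label{lem:select}
Fix $R$, $\mu$, and $\varepsilon\in(0,1)$. For every sufficiently large $B$ there exist a finite abelian group $A$, a real $\rho\in(0,1)$, a set $\cZ\subseteq\F_2^B$, and a set $\cP_{\bz,\sigma}\subseteq A^B$ for each plan $(\bz,\sigma)$, with the following properties.
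\begin{itemize}
\item[(1)] Membership in $\cP_{\bz,\sigma}$ does not depend on the entries indexed by $J(\sigma)$. If $g\notin J(\sigma)$ and all the entries other than the $g$th are fixed, then exactly $\rho\abs{A}$ values of the $g$th entry yield a member of $\cP_{\bz,\sigma}$.
\item[(2)] $\rho\,\Lambda\abs{\cZ}\le2^B$.
\item[(3)] For at least a fraction $1-\varepsilon$ of the pairs $(\bu,\bv)\in\F_2^B\times A^B$, there is a plan $(\bz,\sigma)$ with pattern $\bu$ such that $\bv\in\cP_{\bz,\sigma}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $L=\mu R$ and $\xi=\varepsilon/7$, and fix a prime $p\ge\xi^{-3}$. Every $L$-subset of $[B]$ is the support of $M=L!/(R!)^\mu$ chains, which we number by the elements $\iota(\sigma)\in\Z_M$. Note that $\Lambda=M\binom{B}{L}$.

We first choose $\cZ$. Put each word of $\F_2^B$ in $\cZ$ independently with probability $(1-\xi)p/\binom{B}{L}$. For $\bu\in\F_2^B$, let
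\[
\cJ_\bu\triangleq\{J\subseteq[B]~:~\abs{J}=L,\ \bu+\one_J\in\cZ\}~.
\]
Call $\bu$ \Emph{good} if the members of $\cJ_\bu$ are pairwise disjoint and $(1-2\xi)p<\abs{\cJ_\bu}<p$.

The size of $\cJ_\bu$ is binomial with mean $(1-\xi)p$. By Chebyshev's inequality, the size condition fails with probability at most $1/(\xi^2p)\le\xi$. The expected number of intersecting pairs in $\cJ_\bu$ is at most $p^2L^2/B$, which is at most $\xi$ for large $B$. Hence, by Markov's inequality, with probability at least $1/2$ all but a fraction $4\xi$ of the words $\bu$ are good. Furthermore, $\abs{\cZ}$ is binomial with a mean that tends to infinity with $B$, so
\begin{equation}
\label{eq:Zsize}
\abs{\cZ}\le 2^Bp\Big/\binom{B}{L}
\end{equation}
with probability tending to one. Fix a set $\cZ$ with both properties.

Next, we define a linear form $f_{\bu,J}$ on $\F_p^B$ for each $\bu$ and each $J\in\cJ_\bu$. If $\bu$ is not good, let $f_{\bu,J}(\ba)=\sum_{g\notin J}a_g$. If $\bu$ is good, write $\cJ_\bu=\{J_1,\ldots,J_\nu\}$. Set $e_g=i$ when $g\in J_i$, and $e_g=0$ when $g$ lies in none of these sets, and let
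\begin{equation}
\label{eq:pencil}
f_{\bu,J_i}(\ba)=\sum_{g\in[B]}(e_g-i)\,a_g~.
\end{equation}
Here $\nu<p$. Thus, in both cases the coefficient of $a_g$ in $f_{\bu,J}$ is nonzero exactly when $g\notin J$.

Take $A=\F_p\times\Z_M$ and $\rho=1/(pM)$. For a plan $(\bz,\sigma)$ with pattern $\bu$ and support $J=J(\sigma)$, define
\[
\cP_{\bz,\sigma}\triangleq\Bigl\{(\ba,\bb)\in\F_p^B\times\Z_M^B~:~f_{\bu,J}(\ba)=0,\ \ \sum_{g\notin J}b_g=\iota(\sigma)\Bigr\}~.
\]
Property~(1) follows from the observation on the coefficients, and property~(2) follows from~(\ref{eq:Zsize}).

To prove~(3), let $\bu$ be good and let $(\ba,\bb)$ be uniformly distributed. Since $\nu\ge2$, the values $e_g$ are not all equal, and so the pair $(\sum_ga_g,\sum_ge_ga_g)$ is uniform in $\F_p^2$. With probability $(1-1/p)\nu/p\ge1-3\xi$, the first sum is nonzero and the second sum is $i$ times the first for some $i\in[\nu]$. In that event $f_{\bu,J_i}(\ba)=0$, and one of the $M$ chains with support $J_i$ satisfies the condition on $\bb$. The total fraction of exceptional pairs is at most $4\xi+3\xi=\varepsilon$.
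\end{proof}

The sets $\cP_{\bz,\sigma}$ will be called \Emph{selectors}.

\section{Covering in Steps}
\label{sec:steps}

In this section, we construct codes over a large alphabet whose sizes decrease geometrically from one step to the next, at the same rate as the part that remains uncovered.

\subsection{Definitions and background}
\label{sec:defs}

Fix $R$, $\mu$, $\varepsilon$, and $\beta\in(0,1)$. Fix also $B\ge(\mu+2)R$ for which Lemma~\ref{lem:select} holds, together with the objects that it provides. Write
\[
N=B-(\mu-1)R,\qquad m=\binom{N}{R},\qquad\gamma=\beta^R,\qquad\rho_k=\rho\,(1-\gamma)^{k-1}~,
\]
and note that $N\ge3R$.

Let $Q$ be a multiple of $\abs{A}^{2^B}$. Our alphabet is an abelian group $G$ of order $Q$, which is the direct product of a cyclic group and $2^B$ copies of $A$, one for each $\bu\in\F_2^B$. For $\bh\in G^B$, we denote by $\bh^{(\bu)}\in A^B$ its entrywise projection onto the copy indexed by $\bu$. Throughout this section, $o(1)$ refers to $Q\to\infty$ with all the other parameters fixed.

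An \Emph{environment} is a list $\omega=(\omega_g)_{g\in[B]}$ of subsets of $G$. (In Section~\ref{sec:turan}, $\omega_g$ will be the set of checksums that block $g$ can reach by one deletion.) In a \Emph{random environment}, each element of $G$ belongs to each $\omega_g$ with probability $\beta$, independently.

For $k\in[\mu]$, a \Emph{$k$-frame} $\phi=(I_1,\ldots,I_{k-1},*,I_{k+1},\ldots,I_\mu)$ is a chain whose $k$th entry has been erased. Let $J(\phi)$ be the union of its remaining entries, and let $W(\phi)=[B]\setminus J(\phi)$, so that $\abs{W(\phi)}=N$. For an $R$-subset $I\subseteq W(\phi)$, we denote by $\phi[I]$ the chain obtained by inserting $I$ in the erased place. For each $k$, there are $\Lambda/m$ $k$-frames.

A \Emph{code system} assigns to each $\bz\in\cZ$, each $k$-frame $\phi$ (for each $k\in[\mu]$), and each environment $\omega$, a possibly empty code $\cD_{\bz,\phi}(\omega)\subseteq G^{W(\phi)}$, such that:
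\begin{itemize}
\item[(D1)] distinct codewords are at Hamming distance at least $R+1$;
\item[(D2)] the code depends on $\omega$ only through the sets $\omega_g$ with $g\in I_1\cup\cdots\cup I_{k-1}$;
\item[(D3)] $\abs{\cD_{\bz,\phi}(\omega)}\le\rho_kQ^{N-R}$.
\end{itemize}

Given a code system and an environment, the \Emph{run} of a plan $(\bz,\sigma)$ with pattern $\bu$ on a word $\bh\in G^B$ is defined as follows. The run is \Emph{alive at step~$1$} if $\bh^{(\bu)}\in\cP_{\bz,\sigma}$. Suppose that it is alive at step $k\le\mu$, and let $\phi$ be the $k$-frame obtained from $\sigma=(I_1,\ldots,I_\mu)$. We look for a codeword $\bc\in\cD_{\bz,\phi}(\omega)$ that agrees with $\bh$ outside $J(\sigma)$. By~(D1), there is at most one.
\begin{itemize}
\item If there is none, the run is \Emph{stuck at step $k$}, and it stops.
\item Otherwise, $(c_g)_{g\in I_k}$ is the \Emph{target} at step $k$. If $c_g\in\omega_g$ for every $g\in I_k$, the run \Emph{succeeds} and stops. If not, it is \Emph{alive at step $k+1$}.
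\end{itemize}
A run reads only the entries of $\bh$ outside $J(\sigma)$. By~(D2), these entries and the sets $\omega_g$ with $g\in I_1\cup\cdots\cup I_{k-1}$ determine whether the run is alive at step $k$, whether it is stuck there, and its target at that step.

\begin{lemma}
\label{lem:targets}
Fix a plan $(\bz,\sigma)$ and an environment. Suppose that $\bh$ and $\bh'$ differ in exactly one entry outside $J(\sigma)$, and that the runs on both words have targets at step $k$. Then these targets differ in all their $R$ entries.
\end{lemma}

\begin{proof}
The two corresponding codewords differ in exactly one entry outside $I_k$. The claim follows from~(D1).
\end{proof}

We will use the following theorem of Pippenger, which extends results of R\"odl~\cite{Ro85} and of Frankl and R\"odl~\cite{FR85b}.

\begin{theorem}[{see \cite[Thm.~4.7.1]{AS08}}]
\label{thm:nibble}
For every integer $m\ge2$ and reals $\kappa\ge1$ and $\alpha>0$, there exist $\theta>0$ and $\Delta_0$ for which the following holds. Let $\cH$ be an $m$-uniform hypergraph on $V$ vertices, and let $\Delta_0\le\Delta\le V/2$. Suppose that all but at most $\theta V$ vertices have degree between $(1-\theta)\Delta$ and $(1+\theta)\Delta$, that all degrees are less than $\kappa\Delta$, and that any two vertices lie in fewer than $\theta\Delta$ common edges. Then $\cH$ contains at least $(1-\alpha)V/m$ pairwise disjoint edges.
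\end{theorem}

In~\cite{AS08}, the theorem is stated for hypergraphs without isolated vertices, and it yields a cover by at most $(1+\alpha')V/m$ edges for any prescribed $\alpha'>0$. The form above follows by discarding the isolated vertices, and then discarding the at most $2\alpha'V$ edges of the cover that meet another edge of the cover.

\subsection{Existence of code systems}

We construct the codes by induction on $k$. Say that step $k$ is \Emph{reliable} if, for every plan, the run on a uniformly random word in an independent random environment is stuck at step $k$ with probability $o(1)$. The next lemma shows that, after reliable steps, the surviving cylinders behave like independent sets.

Fix $\bz\in\cZ$ and a $k$-frame $\phi$, and write $W=W(\phi)$. Let $U$ be a nonempty subset of $W$. Choose $\bh\in G^W$ uniformly, and obtain $\bh'$ from $\bh$ by replacing the entries indexed by $U$ with new independent uniform values. A \Emph{test} is a pair of one of the following two kinds, where $I$ is an $R$-subset of $W$:
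\[
(I,\bh)\qquad\text{or}\qquad(I,\bh')\ \ \text{with}\ \ U\not\subseteq I~.
\]
We identify a test with the run of the plan $(\bz,\phi[I])$ on the indicated word. This is well defined, since the run reads only the entries indexed by $W\setminus I$. All the tests use the same random environment, which is independent of $(\bh,\bh')$.

\begin{lemma}
\label{lem:indep}
Suppose that the codes of steps $1,\ldots,k-1$ satisfy (D1)--(D3) and that these steps are reliable. Then any $j$ distinct tests are all alive at step $k$ with probability $\rho_k^j+o(1)$.
\end{lemma}

\begin{proof}
We show by induction on $l\in[k]$ that the tests are all alive at step $l$ with probability $\rho_l^j+o(1)$.

Consider first $l=1$. Distinct sets $I$ give plans with distinct patterns, so their selectors are applied to different copies of $A$ in $G$. The projections of $(\bh,\bh')$ onto these copies are mutually independent. It therefore suffices to consider a single set $I$. By Lemma~\ref{lem:select}(1), the test $(I,\bh)$ is alive with probability $\rho$. If $U\not\subseteq I$, then the same property, applied to some $g\in U\setminus I$, shows that $(I,\bh')$ is alive with conditional probability $\rho$ given $\bh$. This settles the case $l=1$.

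Now let $l<k$. All the chains $\phi[I]$ have the same first $l$ entries $I_1,\ldots,I_l$. We consider two exceptional events.

\Emph{Event 1:} One of the tests is stuck at step $l$. Each test is a run on a uniform word, and step $l$ is reliable. Hence, this event has probability $o(1)$.

\Emph{Event 2:} Two of the tests have targets at step $l$ that agree in some entry. Regard the $N$ entries of $\bh$ and the $\abs{U}$ new entries of $\bh'$ as independent variables. Each test reads exactly $N-R$ of them. Distinct tests read distinct sets of variables: two tests of the same kind read different sets of positions, and a test of the second kind reads at least one new variable, whereas a test of the first kind reads none. Thus, given two tests, some variable is read by the first and not by the second. Fix the environment and all the other variables. The target of the second test, if it exists, is then fixed. By Lemma~\ref{lem:targets}, for each $g\in I_l$, at most one value of the remaining variable makes the two targets agree in entry $g$. Hence, this event has probability at most $j^2R/Q=o(1)$.

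Condition on $\bh$, $\bh'$, and the sets $\omega_g$ with $g\in I_1\cup\cdots\cup I_{l-1}$. This determines which tests are alive at step $l$, their targets, and whether either exceptional event occurs. Suppose that all $j$ tests are alive and neither event occurs. Then the targets specify $jR$ distinct pairs $(g,c)\in I_l\times G$. The corresponding events $c\in\omega_g$ are independent of each other and of the conditioning, and each has probability $\beta$. Therefore, all the tests are alive at step $l+1$ with conditional probability $(1-\gamma)^j$. Since $\rho_{l+1}=(1-\gamma)\rho_l$, the induction step follows.
\end{proof}

\begin{theorem}
\label{thm:system}
There exist code systems, one for each $Q$, in which all $\mu$ steps are reliable.
\end{theorem}

\begin{proof}
Suppose that the codes of steps $1,\ldots,k-1$ have been chosen and that these steps are reliable. Fix $\bz\in\cZ$ and a $k$-frame $\phi$, and write $W=W(\phi)$. For each $R$-subset $I\subseteq W$, let $\cL_I=\cL_I(\omega)\subseteq G^{W\setminus I}$ be the set of words on which the run of $(\bz,\phi[I])$ is alive at step $k$. Call a word $\bc\in G^W$ \Emph{eligible} if its restriction to $W\setminus I$ lies in $\cL_I$ for every $I$.

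Define an $m$-uniform hypergraph $\cH=\cH(\omega)$ whose vertices are the pairs $(I,\bv)$ with $\bv\in\cL_I$. Each eligible word contributes one edge, which consists of its $m$ restrictions. Distinct words give distinct edges, since $N>R$. Two edges are disjoint exactly when the two words are at distance at least $R+1$. We verify the conditions of Theorem~\ref{thm:nibble} for most environments.

First, apply Lemma~\ref{lem:indep} with $U=W$ to the tests $(I,\bh)$ and $(I,\bh')$. It shows that the random variable $\abs{\cL_I}/Q^{N-R}$ has mean $\rho_k+o(1)$ and second moment $\rho_k^2+o(1)$. Hence, with probability $1-o(1)$, the number of vertices of $\cH$ is
\begin{equation}
\label{eq:vertices}
V=(1+o(1))\,m\rho_kQ^{N-R}~.
\end{equation}

Next, we consider the degrees. For $\bv\in G^{W\setminus I}$, let $d_I(\bv)$ be the fraction of the $Q^R$ extensions of $\bv$ to $G^W$ that are eligible. Let $\chi_I$ be the indicator function of $\cL_I$, and note that $d_I\chi_I=d_I$. Apply Lemma~\ref{lem:indep} with $U=I$. There are now $2m-1$ tests, and they are all alive at step $k$ exactly when both $\bh$ and $\bh'$ are eligible. Taking expectations over $\omega$ and a uniform $\bv$, we get
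\[
\E\,\chi_I=\rho_k+o(1),\qquad\E\,d_I=\rho_k^m+o(1),\qquad\E\,d_I^2=\rho_k^{2m-1}+o(1)~,
\]
and, so,
\[
\E\bigl(d_I-\rho_k^{m-1}\chi_I\bigr)^2=\rho_k^{2m-1}-2\rho_k^{2m-1}+\rho_k^{2m-1}+o(1)=o(1)~.
\]
Let $\Delta=\rho_k^{m-1}Q^R$. By Markov's inequality and~(\ref{eq:vertices}), with probability $1-o(1)$ all but $o(V)$ vertices have degree $(1+o(1))\Delta$. In every environment, all degrees are at most $Q^R=O(\Delta)$, and any two vertices lie in at most $Q^{R-1}=o(\Delta)$ common edges. Finally,~(\ref{eq:vertices}) and $N\ge3R$ give $V\ge2\Delta$ for large $Q$. By Theorem~\ref{thm:nibble}, with probability $1-o(1)$ the hypergraph has $(\rho_k-o(1))Q^{N-R}$ pairwise disjoint edges.

Among the sets of at most $\rho_kQ^{N-R}$ pairwise disjoint edges of $\cH$, choose a largest one by a rule that depends only on $\cH$. Let $\cD_{\bz,\phi}(\omega)$ be the corresponding set of eligible words. Then (D1) and (D3) hold. Condition (D2) holds as well, since $\cH$ depends only on the sets $\omega_g$ with $g\in I_1\cup\cdots\cup I_{k-1}$. Moreover,
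\[
\E\abs{\cD_{\bz,\phi}}=(\rho_k-o(1))\,Q^{N-R}~.
\]
For each $I$, the restrictions of the codewords to $W\setminus I$ are distinct members of $\cL_I$. Therefore, the run of $(\bz,\phi[I])$ is stuck at step $k$ with probability
\[
\bigl(\E\abs{\cL_I}-\E\abs{\cD_{\bz,\phi}}\bigr)\big/Q^{N-R}=o(1)~.
\]
We carry out this construction for every $\bz\in\cZ$ and every $k$-frame. Since each chain has the form $\phi[I]$ for some $k$-frame $\phi$, step $k$ is reliable.
\end{proof}

\begin{corollary}
\label{cor:success}
Take the code systems of Theorem~\ref{thm:system}. Let $\bu\in\F_2^B$ and $\bh\in G^B$ be uniform and let $\omega$ be a random environment, all independent. With probability at least $1-\varepsilon-(1-\gamma)^\mu-o(1)$, some plan with pattern $\bu$ has a successful run on $\bh$.
\end{corollary}

\begin{proof}
Fix a plan. Its target at step $k$ is determined without the sets $\omega_g$, $g\in I_k$. Hence, a run that has a target at step $k$ succeeds there with conditional probability $\gamma$. It follows that the probability of being alive at step~$1$ and never succeeding is at most $\rho(1-\gamma)^\mu+o(1)$.

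There are $\Lambda\abs{\cZ}$ plans, and each has pattern $\bu$ with probability $2^{-B}$. By Lemma~\ref{lem:select}(2), the probability that some plan with pattern $\bu$ is alive at step~$1$ and never succeeds is at most $(1-\gamma)^\mu+o(1)$. By Lemma~\ref{lem:select}(3), the probability that no plan with pattern $\bu$ is alive at step~$1$ is at most $\varepsilon$.
\end{proof}

\section{Construction of Tur\'an Systems}
\label{sec:turan}

In this section, we turn a code system into a code that covers almost every word by deletions, and then complete it to a Tur\'an system. We say that a code $\cC$ \Emph{covers} a word $\bx$ if deleting some $R$ letters from $\bx$ yields a codeword of $\cC$.

\begin{lemma}
\label{lem:almost}
Fix $R\ge1$, $\delta\in(0,1/4)$, and $\varepsilon\in(0,1)$. For every sufficiently large $s$ there exist a finite alphabet $\Sigma$, an integer $\ell$ with $R\le\ell\le(1-\delta)s$, and a random code $\cC\subseteq\Sigma^{\ell-R}$ with the following properties.
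\begin{itemize}
\item[(1)] Each word of $\Sigma^{\ell-R}$ belongs to $\cC$ with probability at most $R!/((1-4\delta)s)^R$.
\item[(2)] A uniform word of $\Sigma^\ell$, chosen independently of $\cC$, is covered by $\cC$ with probability at least $1-3\varepsilon$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\beta=1-e^{-\delta}$, so that $\beta\ge\delta(1-\delta)$. Choose $\mu$ with $(1-\beta^R)^\mu\le\varepsilon$. Then choose $B$ as in Section~\ref{sec:defs}, large enough that $B-\mu R\ge(1-\delta)B$. These choices do not depend on $s$. Let $Q$ be the smallest multiple of $\abs{A}^{2^B}$ for which $\delta BQ\ge(1-2\delta)s$. Take the code system of Theorem~\ref{thm:system}, and let $\Sigma=[B]\times G$.

Choose offsets $\bu^*\in\F_2^B$ and $\bh^*\in G^B$ uniformly and independently. They are the only randomness in the code. For a word $\bx$ over $\Sigma$ of any length, define $\bu(\bx)$, $\bh(\bx)$, and $\omega(\bx)$ as follows. If $(g,a_1),\ldots,(g,a_j)$ are the letters of $\bx$ whose first component is $g$, listed with multiplicity, then
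\[
u_g(\bx)=(u^*_g+j)\bmod2,\qquad h_g(\bx)=h^*_g+\sum_{i=1}^ja_i,\qquad\omega_g(\bx)=\{h_g(\bx)-a_i~:~i\in[j]\}~.
\]
Let $\cC^*$ be the set of all words $\by$ for which there is a frame $\phi$ (a $k$-frame for some $k$) such that
\begin{equation}
\label{eq:member}
\bz\triangleq\bu(\by)+\one_{J(\phi)}\in\cZ\qquad\text{and}\qquad\bh(\by)|_{W(\phi)}\in\cD_{\bz,\phi}(\omega(\by))~.
\end{equation}
The code $\cC$ will consist of the words of $\cC^*$ of one suitable length.

We start with property~(1). Fix a word $\by$ and a $k$-frame $\phi$. The first condition in~(\ref{eq:member}) holds with probability $\abs{\cZ}/2^B$. By~(D2), the code in the second condition is determined by $\bu^*$ and $\bh^*|_{J(\phi)}$. Given these, the word $\bh(\by)|_{W(\phi)}$ is uniform. Hence, by~(D3) and Lemma~\ref{lem:select}(2),
\[
\Pr(\by\in\cC^*)\le\sum_{k=1}^\mu\frac{\Lambda}{m}\cdot\frac{\abs{\cZ}}{2^B}\cdot\frac{\rho(1-\gamma)^{k-1}}{Q^R}\le\frac{1}{m\gamma Q^R}=\frac{1}{m(\beta Q)^R}~.
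\]
Now, $m\ge(B-\mu R)^R/R!$ and
\[
(B-\mu R)\,\beta Q\ge(1-\delta)^2(1-2\delta)s\ge(1-4\delta)s~,
\]
which gives the required bound.

We turn to property~(2). Suppose that a plan $(\bz,\sigma)$ with pattern $\bu(\bx)$ has a successful run on $\bh(\bx)$ in the environment $\omega(\bx)$. Let $k$ be the step at which it succeeds, and let $\phi$ and $\bc$ be the frame and the codeword of that step. For each $g\in I_k$, we have $c_g\in\omega_g(\bx)$, so $\bx$ contains the letter $(g,h_g(\bx)-c_g)$. Delete one copy of each of these $R$ letters. The resulting word $\by$ satisfies
\[
\bu(\by)=\bz+\one_{J(\phi)},\qquad\bh(\by)|_{W(\phi)}=\bc,\qquad\omega_g(\by)=\omega_g(\bx)\ \ \text{for all}\ g\in J(\phi)~.
\]
By~(D2), we have $\by\in\cC^*$, and thus $\cC^*$ covers $\bx$.

Now let $\bx$ be a random word, independent of the offsets, whose length is Poisson with mean $\delta BQ$ and whose letters are independent and uniform. The multiplicities of the $BQ$ letters are independent Poisson variables with mean $\delta$. Hence, each letter appears in $\bx$ with probability $\beta$, independently of the others. Because of the offsets, the pair $(\bu(\bx),\bh(\bx))$ is uniform and independent of $\bx$. Conditioned on this pair, each $\omega_g(\bx)$ is the image, under a fixed bijection of $G$, of the set of elements $a$ for which $(g,a)$ appears in $\bx$. So $\omega(\bx)$ is a random environment that is independent of the pair. By Corollary~\ref{cor:success}, the word $\bx$ is uncovered with probability at most $2\varepsilon+o(1)$ as $s\to\infty$.

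Finally, $\delta BQ=(1-2\delta)s+O(1)$, so the length of $\bx$ lies between $R$ and $(1-\delta)s$ with probability $1-o(1)$. For large $s$, there is therefore a length $\ell$ in this range for which the conditional probability of being uncovered is at most $3\varepsilon$. Given this length, $\bx$ is uniform in $\Sigma^\ell$ and independent of the offsets. We take $\cC=\cC^*\cap\Sigma^{\ell-R}$.
\end{proof}

We can now prove the main result.

\begin{theorem}
\label{thm:main}
For every integer $R\ge1$ and real $\eta>0$, there exists $r_0$ such that for all $r\ge r_0$ and all $n\ge r+R$,
\[
\binom{n}{r}\Big/\binom{r+R}{R}\ \le\ T(n,r+R,r)\ \le\ (1+\eta)\binom{n}{r}\Big/\binom{r+R}{R}~.
\]
\end{theorem}

\begin{proof}
The lower bound is~(\ref{eq:sphere}). For $s>R$, let $F(s)=\binom{s}{R}t(s,s-R)$. We need to show that $\limsup_{s\to\infty}F(s)\le1$.

Fix $\zeta\in(0,1/2]$. Choose $\delta\in(0,1/4)$ with $(1-4\delta)^{-R}\le1+\zeta$, and then choose $\varepsilon>0$ with $3\varepsilon(2/\delta)^R\le\zeta$. For large $s$, take $\Sigma$, $\ell$, and $\cC$ from Lemma~\ref{lem:almost}, and put $s'=s-\ell$. Then $\delta s\le s'<s$, and we may assume that $s'-R\ge\delta s/2$.

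Let $n\ge s$. Label the points of $[n]$ by independent uniform letters of $\Sigma$. The \Emph{word} of a subset of $[n]$ is the list of the labels of its points, with the points taken in increasing order. Let $\cF'$ be the image of a smallest $(n,s',s'-R)$ Tur\'an system under a uniformly random permutation of $[n]$. The code, the labels, and the permutation are mutually independent. Let $\cF$ consist of the $(s-R)$-subsets $Y$ that satisfy at least one of the following conditions:
\begin{itemize}
\item[(i)] the word of the first $\ell-R$ points of $Y$ belongs to $\cC$;
\item[(ii)] the word of the first $\ell$ points of $Y$ is not covered by $\cC$, and the remaining $s'-R$ points form a member of $\cF'$.
\end{itemize}
We claim that $\cF$ is always an $(n,s,s-R)$ Tur\'an system. Let $X$ be an $s$-subset of $[n]$, and let $\bx$ be the word of its first $\ell$ points.

\Emph{Case 1:} $\bx$ is covered by $\cC$. Deleting $R$ suitable points from the first $\ell$ points of $X$ yields a set that satisfies~(i).

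\Emph{Case 2:} $\bx$ is not covered by $\cC$. The last $s'$ points of $X$ contain a member of $\cF'$. Deleting the other $R$ of these points yields a set that satisfies~(ii).

This proves the claim. By Lemma~\ref{lem:almost}, each $(s-R)$-subset belongs to $\cF$ with probability at most
\[
\frac{R!}{((1-4\delta)s)^R}+3\varepsilon\,t(s',s'-R)~.
\]
This bound holds for every $n\ge s$, so it is also an upper bound on $t(s,s-R)$. Using $\binom{s}{R}\le s^R/R!$ and $\binom{s}{R}/\binom{s'}{R}\le(s/(s'-R))^R\le(2/\delta)^R$, we obtain, for all large $s$,
\begin{equation}
\label{eq:recursion}
F(s)\le1+\zeta+\zeta\,F(s'),\qquad\text{where}\quad\delta s\le s'<s~.
\end{equation}
Since $\zeta\le1/2$, induction on $s$ shows that $F$ is bounded. Since $s'\to\infty$ as $s\to\infty$, it then follows from~(\ref{eq:recursion}) that $\limsup_{s\to\infty}F(s)\le(1+\zeta)/(1-\zeta)$. Letting $\zeta\to0$ completes the proof.
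\end{proof}

Equation~(\ref{eq:main}) follows at once. For radius one, Theorem~\ref{thm:main} matches de Caen's lower bound asymptotically.

\begin{corollary}
As $r\to\infty$, we have $t(r+1,r)=(1+o(1))/r$. Equivalently, the largest limiting edge density of $r$-uniform hypergraphs with no complete subhypergraph on $r+1$ vertices is $1-(1+o(1))/r$.
\end{corollary}

\section{Covering Designs and Asymmetric Covering Codes}
\label{sec:codes}

In this section, we present two consequences of Theorem~\ref{thm:main}. The first extends R\"odl's theorem from a fixed block size to all block sizes $k$ for which $n-k$ is large.

\begin{corollary}
\label{cor:designs}
Let $R\ge1$ and $\eta>0$, and let $r_0$ be as in Theorem~\ref{thm:main}. For all $k\ge R$ and all $n\ge k+r_0$,
\[
\binom{n}{k-R}\Big/\binom{k}{R}\ \le\ C(n,k,k-R)\ \le\ (1+\eta)\binom{n}{k-R}\Big/\binom{k}{R}~.
\]
\end{corollary}

\begin{proof}
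Apply~(\ref{eq:complement}) and Theorem~\ref{thm:main} with $r=n-k$, and use the identity $\binom{n}{k}\binom{k}{R}=\binom{n}{k-R}\binom{n-k+R}{R}$.
\end{proof}

A code in $\F_2^n$ is an \Emph{asymmetric $R$-covering code} if every word of $\F_2^n$ can be turned into a codeword by changing at most $R$ of its ones to zeros. Let $K^+(n,R)$ be the smallest size of such a code. These codes were introduced by Cooper, Ellis, and Kahng~\cite{CEK02}, who proved that $K^+(n,R)=\Theta(2^n/n^R)$ for fixed $R$. The next result determines the leading constant. The passage from Tur\'an densities to asymmetric covering codes also appears in~\cite[Lemma~2.1]{GKPW26}.

\begin{corollary}
\label{cor:asym}
For every fixed $R\ge1$, as $n\to\infty$,
\[
K^+(n,R)=(1+o(1))\,\frac{R!\;2^{n+R}}{n^R}~.
\]
\end{corollary}

\begin{proof}
Call a word \Emph{typical} if its weight differs from $n/2$ by at most $n^{2/3}$. By the Chernoff bound, only $o(2^n/n^R)$ words are not typical. A codeword that covers a typical word has $(1/2+o(1))n$ zeros, and so it covers at most $(1+o(1))(n/2)^R/R!$ words. This gives the lower bound.

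For the upper bound, take the all-zero word together with a smallest $(n,r+R,r)$ Tur\'an system for each $r\in[n-R]$, identifying subsets with binary words. This is an asymmetric $R$-covering code. By Theorem~\ref{thm:main}, it contains a fraction $(1+o(1))R!/(n/2)^R$ of the words of each typical weight. The other weights contribute $o(2^n/n^R)$ codewords.
\end{proof}

\section{Conclusion and Future Work}
\label{sec:conclude}

For every fixed radius, Tur\'an systems, covering designs, and asymmetric covering codes were shown to approach their sphere-covering bounds. The proof is probabilistic, and it does not give a useful rate of convergence. Several problems remain open.
\begin{enumerate}
\item What is the order of $r\cdot t(r+1,r)-1$? The codes that meet the van Wee bound have relative excess $1/n$. Can Tur\'an systems of radius one have relative excess $O(1/r)$ for all $n$?
\item By a diagonal argument,~(\ref{eq:main}) remains true when $R$ grows sufficiently slowly with $r$. How fast may it grow?
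\item Is there an explicit construction that attains~(\ref{eq:main})?
\item Do asymptotically perfect coverings of fixed radius exist in the Johnson graph $J(n,w)$ whenever both $w$ and $n-w$ tend to infinity? In that setting, a codeword has to serve insertions and deletions at the same time.
\end{enumerate}

\end{document}
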